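\documentclass[11pt]{report}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{chapter}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\td}{\tilde{d}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}

\title{Cell Attachments and the Radical of the Homotopy Lie Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

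\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a simply-connected space with rational homology of finite type
and finite rational Lusternik--Schnirelmann category $c$.
Let $R$ be the radical of the homotopy Lie algebra
$\pi_*(\Omega X)\otimes\Q$.
F\'elix, Halperin, Jacobsson, L\"ofwall and Thomas proved in 1988 that $R$
is finite dimensional and that $\dim R_{\even}\le c$.
It is shown here that $\dim R_{\odd}\le c$ as well.
Thus $\dim R\le 2c$, and the spaces for which equality holds are
determined.
In particular, $N$ rounds of cell attachments produce a radical of
dimension at most $2N$, however many cells are used, and the radical of an
$n$-dimensional finite complex has dimension at most $n$.

The result follows from an inequality for Sullivan algebras which plays
the role of the New Intersection Theorem.
It is proved by rescaling the differential and lifting it to a resolution
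of singularities, where the Grauert--Riemenschneider theorem applies.
\end{abstract}

\tableofcontents

\part{Introduction and Background}

\chapter{Introduction and Summary of Results}

This chapter describes the problem, states the results and explains how
the paper is arranged.

\section{Introduction}

A simply-connected space can be built by attaching cells, and one would
like to understand its homotopy groups in terms of the attaching maps.
The question goes back to Whitehead~\cite{Whi41}.
Over the rationals it concerns the \emph{homotopy Lie algebra}
$L_X=\pi_*(\Omega X)\otimes\Q$, whose enveloping algebra is the loop space
homology of $X$.

An inert attachment~\cite{HL87} replaces this Lie algebra by a quotient.
The free and semi-inert attachments of Bubenik's thesis~\cite{Bub03} may
also add a free Lie algebra.
His separated models~\cite{Bub08} then express $L_X$, for any space built
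in finitely many rounds of attachments, in terms of quotients of free Lie
algebras.
We study the part of $L_X$ that is furthest from being free.
This is the \emph{radical} $R$, the sum of all solvable ideals.
It contains the centre and every finite dimensional ideal.

\medskip
\noindent\textbf{The Radical Problem:}
\emph{Suppose $X$ is obtained from a point by $N$ rounds of cell
attachments, or more generally that its rational category is at most $N$.
How large can the radical of $L_X$ be?}
\medskip

If $X$ is rationally elliptic then $R=L_X$ and the answer is classical.
Halperin~\cite{Hal77} and F\'elix and Halperin~\cite{FH82} showed that in
this case
\begin{equation}\label{eqn-elliptic}
\dim (L_X)_{\odd}\ \le\ \dim (L_X)_{\even}\ \le\ \cat_0X .
\end{equation}
So $\dim L_X\le 2\cat_0X$, and one expects the same bound for the radical
of any space.
F\'elix, Halperin, Jacobsson, L\"ofwall and Thomas~\cite{FHJLT88} proved
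that $R$ is always finite dimensional and that
$\dim R_{\even}\le\cat_0X$.
This is the estimate quoted in~\cite{Bub08}, where the radical is located
relative to the last round of attachments.
For the odd part we know of no published bound in terms of the category.

There are two reasons why the odd part is harder.
The bound on the even part comes from the depth of $L_X$, and odd elements
of the radical do not contribute to the depth (Lemma~\ref{lemma-depth}).
Also, the first inequality in~\eqref{eqn-elliptic} fails for radicals:
$R_{\odd}$ can be arbitrarily large while $R_{\even}=0$
(Example~\ref{eg-odd}).

In this paper we solve the Radical Problem, with the best possible bound.

\section{Summary of results}

Throughout, spaces are simply connected and have rational homology of
finite type.
We write $\cat_0X$ for the rational Lusternik--Schnirelmann category.
The \emph{depth} of a graded Lie algebra $L$ is the least $j$ for which
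$\Ext^j_{UL}(\Q,UL)\ne0$.

\begin{thma}\label{thm-a}
Let $X$ be a space with $c=\cat_0X<\infty$, and let $R$ be the radical of
$L=L_X$. Then \\
(i) $\dim R_{\odd}-\dim R_{\even}\le c-\depth L$, and \\
(ii) each of $\dim R_{\odd}$ and $\dim R_{\even}$ is at most
$c-\depth(L/R)$.
\end{thma}

The bound on $R_{\even}$ is the one from~\cite{FHJLT88}.
The new statements are (i) and the bound on $R_{\odd}$.
Equality holds in both parts for suitable finite complexes, for every $c$
and every value of $\depth(L/R)$ between $0$ and $c$
(Example~\ref{eg-sharp}).

\begin{cor}\label{cor-2c}
Let $X$ be a space with $c=\cat_0X<\infty$. Then $\dim R\le 2c$.
If $L_X$ is infinite dimensional then $\dim R\le 2c-2$.
Equality $\dim R=2c$ holds if and only if $X$ has a minimal model
\[
\Lambda(a_1,\dots,a_c,w_1,\dots,w_c),\qquad
da_i=0,\quad dw_i=f_i(a_1,\dots,a_c),
\]
in which the $a_i$ are even and the quadratic parts of $f_1,\dots,f_c$
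form a regular sequence.
\end{cor}

A \emph{spherical $N$-cone} is a space obtained from a point by attaching
a wedge of cells $N$ times.

\begin{cor}\label{cor-cones}
(i) If $X$ is a spherical $N$-cone then $\dim R\le 2N$. \\
(ii) If $X$ is a finite complex of dimension $n$ then $\dim R\le n$.
\end{cor}

For elliptic complexes, (ii) is the familiar inequality
$\dim\pi_*(X)\otimes\Q\le n$; see~\cite{FH79}.

We deduce Theorem~\ref{thm-a} from the following result on Sullivan
algebras, which does not mention the radical.

\begin{thma}\label{thm-b}
Let $(\Lambda V,d)$ be the minimal model of a space $X$ with
$c=\cat_0X<\infty$.
Suppose that $V=A\oplus W\oplus Z$, where $A$ is finite dimensional and
evenly graded, and $W$ is finite dimensional and oddly graded.
Let $\gamma\ge2$ be an integer.
Give $A$ weight $1$ and give $W\oplus Z$ weight $\gamma$.
If every monomial occurring in $dZ$ has weight at least $2\gamma$, then
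\[
(\gamma-1)(\dim A-\dim W)\ \le\ c-\depth L_X .
\]
\end{thma}

\begin{rem}
If $Z=0$ then $\gamma$ is arbitrary, and we recover the first inequality
in~\eqref{eqn-elliptic}.
\end{rem}

Theorem~\ref{thm-b} is modelled on the New Intersection Theorem, and on
the lower bounds for Loewy lengths that Avramov, Buchweitz, Iyengar and
Miller derive from it~\cite{ABIM10}.
Those results concern complexes whose differentials are linear over the
base ring.
They do not apply here.
The elements of $A$ need not be cocycles, so $d$ is only a differential
operator over the polynomial ring $\Lambda A$.
Moreover $\Lambda(A\oplus W)$ need be neither a subalgebra nor a quotient
of the model compatibly with $d$.

Roberts~\cite{Rob80} proved the New Intersection Theorem over $\C$ by
using a resolution of singularities in place of a Cohen--Macaulay module.
We borrow this idea.
It suits our problem because derivations lift to a functorial resolution.
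The new steps are a normal form for the model, a bound on the poles of a
\v{C}ech cocycle, and a rescaling of $d$ which produces the variety to be
resolved.

\section{Outline of the paper}

Chapter~\ref{ch-models} recalls the facts we need about category and
depth.
Chapter~\ref{ch-normal} shows that the radical gives a decomposition as in
Theorem~\ref{thm-b}, with $\gamma=2$.
Chapter~\ref{ch-poles} uses the category to construct a \v{C}ech cocycle
with poles of small order.
Chapter~\ref{ch-resolution} proves the vanishing result that limits such
cocycles.
Chapter~\ref{ch-proofs} combines these to prove Theorems~\ref{thm-a}
and~\ref{thm-b} and the corollaries.
Chapter~\ref{ch-examples} contains examples and open questions.

\chapter{Sullivan Models, Category and Depth}\label{ch-models}

Here we fix notation and prove some preliminary lemmas.
Our general reference is~\cite{FHT01}.

\section{The radical and the depth}

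Let $(\Lambda V,d)$ be the minimal Sullivan model of $X$.
Thus $V=V^{\ge2}$ has finite type.
Write $d=d_1+d_2+\cdots$, where $d_iV\subset\Lambda^{i+1}V$.
The suspension $sL$ of $L=L_X$ is dual to $V$, and $(\Lambda V,d_1)$ is
the cochain algebra of $L$.
Note that odd elements of $L$ are dual to even elements of $V$.

\begin{thm}[\cite{FHJLT88}]\label{thm-five}
If $\cat_0X<\infty$ then $\depth L\le\cat_0X$, and the radical $R$ of $L$
is finite dimensional.
\end{thm}

From now on we assume that $c=\cat_0X$ is finite.
Since $L$ lives in positive degrees, a finite dimensional ideal is
nilpotent.
So $R$ is the largest finite dimensional ideal of $L$, and the centre of
$L/R$ is zero.
The next lemma is standard.

\begin{lemma}\label{lemma-depth}
We have $\depth L=\dim R_{\even}+\depth(L/R)$.
If $L\ne R$ then $\depth(L/R)\ge1$.
\end{lemma}

\begin{proof}
If $R\neq0$, let $x$ be a nonzero element of $R$ of highest degree.
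It is central in $L$.
The enveloping algebra $U\langle x\rangle$ of the ideal it spans is
polynomial if $x$ is even and exterior if $x$ is odd, and $UL$ is free
over it.
Hence $\Ext^q_{U\langle x\rangle}(\Q,UL)$ is nonzero for a single $q$.
It is $UL/xUL$ for $q=1$ if $x$ is even, and $xUL$ for $q=0$ if $x$ is
odd.
In both cases this module is a shift of $U(L/\langle x\rangle)$.
The Hochschild--Serre spectral sequence gives
$\depth L=q+\depth(L/\langle x\rangle)$.
The formula follows by induction on $\dim R$.

If $L/R\ne0$ then $L/R$ is not abelian, so it has a nonzero even element.
This element acts injectively on $U(L/R)$.
Therefore $\Ext^0_{U(L/R)}(\Q,U(L/R))=0$.
\end{proof}

\section{A resolution of the truncated model}\label{sec-P}

Let $V'$ be a second copy of $V$, and let $\bar V$ be a copy with
$|\bar v|=|v|-1$.
The multiplication $\Lambda V\otimes\Lambda V'\to\Lambda V$ has a relative
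Sullivan model $(\Lambda V\otimes\Lambda V'\otimes\Lambda\bar V,D)$ in
which
\begin{equation}\label{eqn-path}
D\bar v=v-v'+\omega_v .
\end{equation}
Here $\omega_v$ involves only generators indexed by elements of degree
less than $|v|$, and each of its monomials has a factor in $V\oplus V'$
\cite[\S15(c), Example~1]{FHT01}.
Put
\[
P=\bigl(\Lambda V\otimes(\Lambda V'/\Lambda^{>c}V')\otimes\Lambda\bar V,\ D\bigr).
\]
The relative model is semifree over $\Lambda V'$, so
$P\to\Lambda V/\Lambda^{>c}V$ is a quasi-isomorphism.
Also $P$ is semifree over $\Lambda V$, since it is free on a
non-negatively graded space and $V=V^{\ge2}$.

By~\cite{FH82}, the inequality $\cat_0X\le c$ means that the inclusion of
$\Lambda V$ in a relative Sullivan model of
$\Lambda V\to\Lambda V/\Lambda^{>c}V$ has a retraction.
Lifting $P$ to that model, we obtain a map of differential
$\Lambda V$-modules
\begin{equation}\label{eqn-rho}
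\rho:P\to\Lambda V,\qquad \rho(1)=1 .
\end{equation}
This is the only way in which the category will be used.

Define the \emph{level} of a monomial of $P$ to be its word length in
$V\oplus V'$.
Then $P$ has a $\Lambda V$-basis whose elements have level between $0$
and $c$.
The differential $D$ raises level by at least one.
Let $D_1$ be the part that raises it by exactly one.
Then $(P,D_1)$ is a differential module over $(\Lambda V,d_1)$.
Setting $V'=0$ gives a quotient algebra
\[
K=(\Lambda V\otimes\Lambda\bar V,\ D_1).
\]
By~\eqref{eqn-path}, $K$ is freely generated by $\bar V$ and $D_1\bar V$.
So it is a semifree resolution of $\Q$ over $(\Lambda V,d_1)$, with a
basis in level $0$.

For modules graded by level, $\Hom^j$ will denote the $\Lambda V$-linear
maps that raise level by exactly $j$.
The level on $\Lambda V$ is the word length.
The next lemma is also standard; compare~\cite{FHT88}.

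\begin{lemma}\label{lemma-ext}
$H^j\Hom^*(K,(\Lambda V,d_1))\cong\Ext^j_{UL}(\Q,UL)$.
\end{lemma}

\begin{proof}
Let $K'=\Lambda V\otimes(UL)^\sharp$ be the dual of the
Chevalley--Eilenberg resolution $\Lambda sL\otimes UL$.
It is another semifree resolution of $\Q$ with a basis in level $0$.
So $K$ and $K'$ are homotopy equivalent by maps that preserve level.
Since everything has finite type,
\[
\Hom^j(K',\Lambda V)=\Hom_\Q((UL)^\sharp,\Lambda^jV)
=\Hom_\Q(\Lambda^jsL,UL).
\]
This is the Chevalley--Eilenberg complex of $L$ with coefficients in $UL$.
\end{proof}

\section{Inverting even generators}

An even element $a$ of a commutative differential graded algebra can be
inverted even if it is not a cocycle.
One sets $d(a^{-1})=-a^{-2}da$.
For $a\in V$ we give $a^{-1}$ word length and level $-1$.

\begin{lemma}\label{lemma-local}
Let $0\neq a\in V$ have even degree.
Then $1$ is a boundary in $(\Lambda V[a^{-1}],d)$.
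It is also the boundary of an element of level $-1$ in $K[a^{-1}]$.
\end{lemma}

\begin{proof}
Let $\mathfrak n\subset P$ be the ideal generated by $V'$ and the odd
elements.
Every element of $\mathfrak n$ is nilpotent.
By~\eqref{eqn-path} and induction on degree, $V$ lies in the ideal
generated by $\mathfrak n$ and the elements $D\bar v$ with $v$ even.
So
\[
a\equiv\sum_i\phi_i\,D\bar v_i \pmod{\mathfrak n},
\]
where the $\phi_i$ are even and the $\bar v_i$ are odd.
Put $\eta=a^{-1}\sum\phi_i\bar v_i$.
Then $D\eta\equiv1$ modulo $\mathfrak n[a^{-1}]$.
Thus $D\eta$ is an invertible cocycle of $P[a^{-1}]$, and
$1=D(\eta\,(D\eta)^{-1})$.
Applying the localization of $\rho$ proves the first statement.

The same argument works for $D_1$.
Project the resulting primitive to $K[a^{-1}]$ and take its component of
level $-1$.
\end{proof}

\part{The Bound on the Radical}

\chapter{A Normal Form for the Model}\label{ch-normal}

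We now choose generators of the model that are adapted to the radical.
The fact that $R$ is an ideal controls the quadratic part of $d$.
Its maximality gives some control of the cubic part.

\begin{prop}\label{prop-normal}
The generating space of the minimal model can be chosen in the form
$V=Y\oplus Z$, where $Y\cong(sR)^\sharp$, so that \\
(a) $d_1Z\subset\Lambda^2Z$, and \\
(b) $d_2Z$ lies in the ideal generated by $Z$.
\end{prop}

\begin{proof}
Let $Z\subset V$ be the annihilator of $sR$, and let $Y$ be a graded
complement.
Since $R$ is an ideal, (a) holds, and $(\Lambda Z,d_1)$ is the cochain
algebra of $L/R$.
Let $\bar d_1$ be the differential induced by $d_1$ on
$\Lambda Y=\Lambda V/(Z)$.
Let $\kappa:Z\to\Lambda^3Y$ be the reduction of $d_2|_Z$ modulo $(Z)$.
We must arrange that $\kappa=0$.

Given a degree preserving linear map $\beta:Z\to\Lambda^2Y$, we may
replace each generator $z\in Z$ by $z-\beta(z)$.
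This does not change the quadratic part of the differential.
By (a), it replaces $\kappa$ by $\kappa-\bar d_1\beta$.
So we may assume that $\kappa(Z)$ lies in a fixed graded complement of
$\bar d_1(\Lambda^2Y)$ in $\Lambda^3Y$.
We claim that then $\kappa=0$.

Suppose not.
Since $\Lambda^3Y$ is finite dimensional, there is a largest $n$ with
$\kappa(Z^n)\ne0$.
Choose a linear form $\lambda$ on $\Lambda^3Y$, supported in degree $n+1$,
such that $\lambda\bar d_1=0$ and $\lambda\kappa\ne0$.
Let $\{z_i\}$ be a basis of $Z$, and consider the derivation
\[
\iota=\sum_i\lambda\kappa(z_i)\,\frac{\partial}{\partial z_i}
\]
of $\Lambda Z$.
It is contraction with a nonzero element $x$ of $s(L/R)$ of degree $n$.

Let $z\in Z$ have degree greater than $n$.
Then $\kappa(z)=0$, so $d_2z=\sum y_iz_i$ plus terms with at least two
factors in $Z$, where $y_i\in\Lambda^2Y$.
Take the component in $\Lambda^3Y\otimes Z$ of the identity
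$d_1d_2z+d_2d_1z=0$.
Using (a), we get
\[
\sum_i\bar d_1y_i\otimes z_i
+\sum_i\kappa(z_i)\otimes\frac{\partial(d_1z)}{\partial z_i}=0 .
\]
Applying $\lambda\otimes1$ gives $\iota(d_1z)=0$.
If $|z|\le n$, then $d_1z$ has no factor of degree $n$, because
$Z=Z^{\ge2}$.
So again $\iota(d_1z)=0$.

Thus $\iota d_1$ vanishes on $Z$.
This says that $s^{-1}x$ is central in $L/R$, whose centre is zero.
The contradiction proves the claim.
\end{proof}

\chapter{\v{C}ech Cocycles with Small Poles}\label{ch-poles}

In this chapter we extend the unit of the model to a cocycle in a \v{C}ech
complex, and bound its poles in terms of the category and the depth.
The argument adapts the proof of the depth inequality in~\cite{FHJLT88}.

\section{The \v{C}ech complex}

Let $(\mathcal A,d)$ be a commutative differential graded algebra, and let
$a_1,\dots,a_r$ be even elements.
For $I\subset\{1,\dots,r\}$ put $\mathcal A_I=\mathcal A[a_i^{-1}:i\in I]$.
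Let $e_1,\dots,e_r$ be anticommuting symbols of degree $1$, and let $e_I$
be the ordered product of the $e_i$ with $i\in I$.
Define
\[
C^p(\mathcal A)=\bigoplus_{|I|=p}e_I\,\mathcal A_I,\qquad
C(\mathcal A)=\bigoplus_{p=0}^rC^p(\mathcal A).
\]
Let $\partial$ be left multiplication by $e_1+\dots+e_r$, and let
$d(e_Ix)=(-1)^{|I|}e_I\,dx$.
With the differential $\partial+d$, $C(\mathcal A)$ is a differential
$\mathcal A$-module.
An element $\xi=\sum\xi_p$, with $\xi_p\in C^p(\mathcal A)$, is a cocycle
exactly when
\begin{equation}\label{eqn-cocycle}
d\xi_0=0\qquad\text{and}\qquad\partial\xi_p+d\xi_{p+1}=0\quad(p\ge0).
\end{equation}
The same definitions apply if $\mathcal A$ is graded only by parity.

\section{The bound on the poles}

\begin{prop}\label{prop-poles}
Let $a_1,\dots,a_r\in V$ be linearly independent elements of even degree,
and put $\beta=c-\depth L$.
There is a cocycle $\xi\in C(\Lambda V)$ such that $\xi_0=1$ and every
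Laurent monomial in $\xi_p$ has word length at least $-\beta-p$.
\end{prop}

\begin{eg}
The model of $\C P^n$ is $\Lambda(a,w)$ with $dw=a^{n+1}$.
Here $c=n$ and the depth is $1$.
The cocycle is $1+e_1w/a^{n+1}$, and $w/a^{n+1}$ has word length
$-n=-\beta-1$.
\end{eg}

\begin{proof}[Proof of Proposition~\ref{prop-poles}]
Write $C=C(\Lambda V)$.
Give an element of word length $\ell$ in $C^p$ the level $\ell+p$.
The differential of $C$ raises level by at least one, and the part that
raises it by exactly one is $\partial+d_1$.
We want a cocycle with $\xi_0=1$ all of whose terms have level at least
$-\beta$.

\medskip\noindent
\emph{Step 1: a vanishing statement.}
Give $P$ the differential $D_1$ and give $C$ the differential
$\partial+d_1$.
We claim that
\begin{equation}\label{eqn-vanish}
H^j\Hom^*(P,C)=0\qquad\text{for }j<-\beta .
\end{equation}

Let $I\neq\emptyset$.
By Lemma~\ref{lemma-local}, the unit of $K_I$ is the boundary of an
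element of level $-1$.
Multiplication by this element is a contracting homotopy of $K_I$ that is
linear over $(\Lambda V)_I$.
Therefore
\[
\Hom^*(K,(\Lambda V)_I)=\Hom^*_{(\Lambda V)_I}(K_I,(\Lambda V)_I)
\]
is acyclic.
Filtering $C$ by $p$ and using Lemma~\ref{lemma-ext}, we find that
$H^j\Hom^*(K,C)=0$ for $j<\depth L$.

Now filter $P$ by word length in $V'$.
This is a finite filtration by differential submodules, and it splits if
the differentials are ignored.
Its quotients are $K\otimes\Lambda^iV'$ for $0\le i\le c$, with zero
differential on $\Lambda^iV'$.
The group $H^j\Hom^*(K\otimes\Lambda^iV',C)$ is, in each degree, a product
of components of $H^{j+i}\Hom^*(K,C)$.
So it vanishes when $j+c<\depth L$.
This proves~\eqref{eqn-vanish}.

\medskip\noindent
\emph{Step 2: a first cocycle.}
Return to the full differentials.
By Lemma~\ref{lemma-local}, $(\Lambda V)_I$ is acyclic for
$I\ne\emptyset$.
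So the projection $C\to C^0=\Lambda V$ is a surjective quasi-isomorphism.
Choose a cocycle $\xi'$ of degree $0$ with $\xi'_0=1$.
With $\rho$ as in~\eqref{eqn-rho}, define
\[
\varphi:P\to C,\qquad\varphi(x)=\rho(x)\,\xi' .
\]
This is a map of differential $\Lambda V$-modules.

Write $\varphi=\sum\varphi_j$ with $\varphi_j\in\Hom^j(P,C)$.
The sum is finite on each element of $P$.
The basis of $P$ has level at most $c$, the values of $\rho$ have
non-negative level, and $\xi'$ has finitely many terms.
Hence $\varphi_j=0$ for all sufficiently negative $j$.

\medskip\noindent
\emph{Step 3: raising the level.}
Let $j$ be least with $\varphi_j\ne0$.
Since $\varphi$ is a chain map, $\varphi_j$ is a cocycle in the complex of
Step~1.
If $j<-\beta$, then by~\eqref{eqn-vanish} it is the boundary there of some
$\psi\in\Hom^{j-1}(P,C)$ of degree $-1$.
Replace $\varphi$ by the chain map
\[
\varphi-(\partial+d)\psi-\psi D .
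\]
This removes $\varphi_j$ and creates no component of lower level.
It does not change the component of $\varphi(1)$ in $C^0$, because
$\Lambda V$ is zero in degree $-1$.

After finitely many steps $\varphi_j=0$ for all $j<-\beta$.
Then $\xi=\varphi(1)$ is the required cocycle.
\end{proof}

\chapter{Derivations and Resolution of Singularities}\label{ch-resolution}

This chapter contains the input from algebraic geometry.
The ground field here is $\C$.
We write $S$ for a finitely generated integral domain over $\C$.

\section{Two properties of resolutions}

\begin{thm}\label{thm-lift}
There is a projective birational morphism $\pi:\mathcal Y\to\Spec S$, with
$\mathcal Y$ smooth and irreducible, such that \\
(a) $\pi$ is an isomorphism over the smooth locus of $\Spec S$, and \\
(b) every $\C$-linear derivation of $S$, extended to the function field,
is a regular vector field on $\mathcal Y$.
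\end{thm}

This is a combination of known results.
By Seidenberg's theorem~\cite{Sei66}, derivations of $S$ extend to its
normalization.
Let $\mathcal Y$ be the functorial resolution of the
normalization~\cite[Theorem~3.36]{Kol07}.
Vector fields on a normal variety lift to its functorial resolution
\cite[Corollary~4.7]{GKK10}.

The next lemma says that the complex
$M=R\Gamma(\mathcal Y,\cO_{\mathcal Y})$ behaves like a Cohen--Macaulay
module.
It is the dual form of the Grauert--Riemenschneider theorem used by
Hartshorne and Ogus~\cite{HO74} and Roberts~\cite{Rob80}.
We recall the proof.

\begin{lemma}\label{lemma-cm}
If $\fa\subset S$ is a proper ideal, then the local cohomology
$H^i_\fa(M)$ vanishes for $i<\hgt\fa$.
\end{lemma}

\begin{proof}
Let $\mathcal I^*$ be the residual complex of $S$, indexed so that
$\mathcal I^j$ is the sum of the injective hulls of $S/\mathfrak p$ over
the primes $\mathfrak p$ of height $j$.
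Let $\omega$ be the finitely generated $S$-module
$\Gamma(\mathcal Y,\omega_{\mathcal Y})$.
By the Grauert--Riemenschneider theorem~\cite{GR70},
$H^i(\mathcal Y,\omega_{\mathcal Y})=0$ for $i>0$.
So Grothendieck duality~\cite{Har66} gives
$M\simeq R\Hom_S(\omega,\mathcal I^*)$.
Therefore
\[
R\Gamma_\fa M\simeq\Hom_S(\omega,\Gamma_\fa\mathcal I^*).
\]
But $\Gamma_\fa\mathcal I^j=0$ for $j<\hgt\fa$.
\end{proof}

\section{A vanishing result for \v{C}ech cocycles}

Suppose that $S$ contains a polynomial ring $\C[\tau]$, and that
$S[\tau^{-1}]$ is smooth.
Let $B$ be a free graded commutative algebra on generators of positive
degree.
Grade $S\otimes B$ by parity, with $S$ even.
Let $\td$ be an odd $\C[\tau]$-linear derivation of $S\otimes B$ with
$\td^2=0$.
We do not assume that $\td$ is $S$-linear.
Finally let
\[
\epsilon:S\otimes B\to\C[\tau]
\]
be a map of $\C[\tau]$-algebras with $\epsilon(B^+)=0$ and
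$\epsilon\td=0$.

\begin{prop}\label{prop-vanish}
Let $a_1,\dots,a_r$ be nonzero elements of $S$, and let $h,N\ge1$.
Assume that $\fa=(\tau,a_1,\dots,a_r)$ is a proper ideal of height at
least $h+1$.
Let $\zeta\in C(S\otimes B)$ be a cocycle such that $\zeta_p$ is divisible
by $\tau^N$ for all $p\ge h$.
Then $\epsilon(\zeta_0)$ is divisible by $\tau^N$.
\end{prop}

\begin{proof}
Take $\pi:\mathcal Y\to\Spec S$ as in Theorem~\ref{thm-lift}.

\medskip\noindent
\emph{Step 1: lifting the differential.}
Let $\{b_k\}$ be a basis of $B^{\odd}$.
For $f\in S$ write $\td f=\sum\theta_k(f)\otimes b_k$.
Each $\theta_k$ is a derivation of $S$.
Only finitely many are nonzero, since $S$ is finitely generated.
By Theorem~\ref{thm-lift}(b), the formula
\[
\td(f\otimes b)=\sum_k\theta_k(f)\otimes b_kb+f\,\td b
\]
defines a derivation of $\cO_{\mathcal Y}(U)\otimes B$ for every open
$U\subset\mathcal Y$.
It is the restriction of the extension of $\td$ to
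$\operatorname{Frac}(S)\otimes B$.
So it has square zero, and it is compatible with restriction and
localization.

Choose a finite affine open cover $\{U_j\}$ of $\mathcal Y$.
Its alternating \v{C}ech complex represents $M$.
Let $T^*$ be the tensor product over $S$ of this complex with
$(C^*(S),\partial)$, and write $\partial$ also for the differential of
$T^*$.
Then $T^*$ represents $R\Gamma_{(a_1,\dots,a_r)}M$, and
$T^0=\prod_j\cO_{\mathcal Y}(U_j)$.
Letting $\td$ act on $T^n\otimes B$ with the sign $(-1)^n$, we obtain a
differential $\partial+\td$ on $T\otimes B$.
The map $S\to\prod_j\cO_{\mathcal Y}(U_j)$ induces a chain map
$C(S\otimes B)\to T\otimes B$ which sends $C^p$ into $T^p\otimes B$.

\medskip\noindent
\emph{Step 2: the cocycle becomes a boundary modulo $\tau^N$.}
The element $\tau$ is a non-zero-divisor on $T$.
So $\bar T=T/\tau^NT$ represents $R\Gamma_{(a_1,\dots,a_r)}\bar M$, where
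$\bar M$ is the cone of $\tau^N:M\to M$.
Since $\tau$ is nilpotent on $H(\bar M)$, this is $R\Gamma_\fa\bar M$.
Hence there are exact sequences
\[
H^i_\fa(M)\to H^i(\bar T,\partial)\to H^{i+1}_\fa(M).
\]
By Lemma~\ref{lemma-cm}, $H^i(\bar T,\partial)=0$ for $i<h$.

Let $\bar\zeta$ be the image of $\zeta$ in $\bar T\otimes B$.
By hypothesis it is a cocycle in $\bar T^{<h}\otimes B$.
Its top component, in $\bar T^p\otimes B$ say, is a $\partial$-cocycle.
So this component equals $\partial\eta$ for some
$\eta\in\bar T^{p-1}\otimes B$, where $\bar T^{-1}=0$.
Subtracting $(\partial+\td)\eta$ gives a cocycle in
$\bar T^{<p}\otimes B$.
Repeating this, we see that $\bar\zeta$ is a boundary.
Comparing components in $\bar T^0\otimes B$, we find for each $j$ an
element $\eta_j\in\cO_{\mathcal Y}(U_j)\otimes B$ with
\begin{equation}\label{eqn-local-boundary}
\zeta_0\equiv\td\eta_j\pmod{\tau^N}.
\end{equation}

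\medskip\noindent
\emph{Step 3: lifting $\epsilon$.}
The restriction of $\epsilon$ to $S$ is a curve
$\Spec\C[\tau]\to\Spec S$.
For $\tau\ne0$ it lies in the smooth locus, and so lifts to $\mathcal Y$.
Since $\pi$ is proper, the lift extends over $\tau=0$.
Let $U_j$ contain the image of $\tau=0$.
Then $\epsilon$ extends to an algebra map
\[
\epsilon:\cO_{\mathcal Y}(U_j)\otimes B\to\C[\tau]_{(\tau)} .
\]
The composite $\epsilon\td$ is a derivation along $\epsilon$.
It vanishes on $B$ by hypothesis, and on $\cO_{\mathcal Y}(U_j)$ because
$\epsilon(b_k)=0$.
So it is zero.
By~\eqref{eqn-local-boundary}, the polynomial $\epsilon(\zeta_0)$ is
divisible by $\tau^N$.
\end{proof}

\chapter{Proofs of the Main Theorems}\label{ch-proofs}

We are now able to prove the results stated in the introduction.

\section{Rescaling the model}

\begin{proof}[Proof of Theorem~\ref{thm-b}]
Let $a_1,\dots,a_r$ and $w_1,\dots,w_t$ be homogeneous bases of $A$ and
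$W$.
Put $h=r-t$ and $\beta=c-\depth L$.
By Theorem~\ref{thm-five}, $\beta\ge0$.
Suppose, for a contradiction, that
\begin{equation}\label{eqn-contra}
(\gamma-1)h\ge\beta+1 .
\end{equation}
In particular $h\ge1$.
Let $\xi$ be the cocycle given by Proposition~\ref{prop-poles} for
$a_1,\dots,a_r$.
For the rest of the proof we extend scalars to $\C$.

\medskip\noindent
\emph{Step 1: the rescaled differential.}
Let $\sigma$ be the $\C[\tau^{\pm1}]$-algebra automorphism of
$\Lambda V[\tau^{\pm1}]$ that multiplies a monomial of weight $n$ by
$\tau^n$.
Define
\[
\td=\tau^{-\gamma}\,\sigma d\sigma^{-1}.
\]
This is a derivation of square zero.
We examine its poles at $\tau=0$.

If $a\in A$ then $\td a=\tau^{-\gamma-1}\sigma(da)$.
Each monomial of $da$ has at least two factors, and at least one of them
is odd.
So it has weight at least $\gamma+1$, and $\td a\in\Lambda V[\tau]$.

If $z\in Z$ then $\td z=\tau^{-2\gamma}\sigma(dz)$.
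This lies in $\Lambda V[\tau]$ by hypothesis.

Finally $\td w_j=\tau^{-2\gamma}\sigma(dw_j)$.
A monomial of $dw_j$ of weight less than $2\gamma$ has at most one factor
in $W\oplus Z$.
Since $dw_j$ is even, this factor must be even.
Hence there is a finite dimensional graded subspace $Z_0\subset Z^{\even}$
such that, for all $j$,
\begin{equation}\label{eqn-polar}
\td w_j=u_j+g_j,\qquad
u_j\in\Lambda^+(A\oplus Z_0)[\tau^{-1}],\quad g_j\in\Lambda V[\tau].
\end{equation}
The point is that there are only $t$ polar parts $u_j$, and that they
involve only even variables.

\medskip\noindent
\emph{Step 2: the ring $S$.}
Write $Z=Z_0\oplus Z_1$, and put
\[
S=\Lambda(A\oplus Z_0)[\tau,u_1,\dots,u_t]\ \subset\
\Lambda(A\oplus Z_0)[\tau^{\pm1}],
\qquad B=\Lambda(W\oplus Z_1).
\]
Then $S$ is a finitely generated domain, and
$S[\tau^{-1}]=\Lambda(A\oplus Z_0)[\tau^{\pm1}]$ is smooth.
We have
\[
\Lambda V[\tau]\ \subset\ S\otimes B\ \subset\ \Lambda V[\tau^{\pm1}].
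\]
By Step~1, $\td$ maps $\Lambda V[\tau]$ into $S\otimes B$.
Applying $\td$ to~\eqref{eqn-polar} gives
$\td u_j=-\td g_j\in S\otimes B$.
Therefore $\td$ preserves $S\otimes B$.

Let $\epsilon:\Lambda V[\tau^{\pm1}]\to\C[\tau^{\pm1}]$ be the map that
sends $V$ to zero.
Then $\epsilon\td=0$ and $\epsilon(u_j)=0$.
So $\epsilon$ maps $S\otimes B$ onto $\C[\tau]$.
It follows that the ideal $\fa=(\tau,a_1,\dots,a_r)$ of $S$ is proper.

Let $n=\dim Z_0$.
The ring $S$ has dimension $r+n+1$.
The $\C$-algebra $S/\fa$ is generated by $Z_0$ and the $u_j$, so it has
dimension at most $n+t$.
Hence
\[
\hgt\fa\ \ge\ r-t+1\ =\ h+1 .
\]

\medskip\noindent
\emph{Step 3: the rescaled cocycle.}
Extend $\sigma$ to the \v{C}ech complex by
$\sigma(a_i^{-1})=\tau^{-1}a_i^{-1}$ and $\sigma(e_i)=e_i$.
Put
\[
\zeta_p=\tau^{\beta+\gamma p}\,\sigma(\xi_p).
\]
Since $\sigma d=\tau^\gamma\td\sigma$, we have
\[
\partial\zeta_p+\td\zeta_{p+1}
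=\tau^{\beta+\gamma p}\,\sigma(\partial\xi_p+d\xi_{p+1})=0 .
\]
Also $\zeta_0=\tau^\beta$.
So $\zeta=\sum\zeta_p$ satisfies~\eqref{eqn-cocycle} for $\td$.

Only the $a_i$ occur in $\xi$ with negative exponents, and they have
weight $1$.
So the weight of each Laurent monomial of $\xi_p$ is at least its word
length, which is at least $-\beta-p$.
Therefore
\[
\zeta_p\in\tau^{(\gamma-1)p}\,C^p(\Lambda V[\tau])
\subset\tau^{(\gamma-1)p}\,C^p(S\otimes B).
\]
By~\eqref{eqn-contra}, $\zeta_p$ is divisible by $\tau^{\beta+1}$ for all
$p\ge h$.
Proposition~\ref{prop-vanish} now says that
$\epsilon(\zeta_0)=\tau^\beta$ is divisible by $\tau^{\beta+1}$.
This is the desired contradiction.
\end{proof}

\section{The radical}

For convenience we repeat the statement.

\begin{thm}[Theorem~\ref{thm-a}]
Let $X$ be a space with $c=\cat_0X<\infty$, and let $R$ be the radical of
$L=L_X$. Then \\
(i) $\dim R_{\odd}-\dim R_{\even}\le c-\depth L$, and \\
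(ii) each of $\dim R_{\odd}$ and $\dim R_{\even}$ is at most
$c-\depth(L/R)$.
\end{thm}

\begin{proof}
(i) Choose $V=Y\oplus Z$ as in Proposition~\ref{prop-normal}.
Put $A=Y^{\even}$ and $W=Y^{\odd}$.
Then $\dim A=\dim R_{\odd}$ and $\dim W=\dim R_{\even}$.

Take $\gamma=2$.
The decomposable monomials of weight less than $4$ are those in
\[
\Lambda^2A,\qquad A\cdot(W\oplus Z),\qquad\text{and}\qquad\Lambda^3A .
\]
By Proposition~\ref{prop-normal}(a) the first two kinds do not occur in
$dZ$.
By Proposition~\ref{prop-normal}(b) neither does the third.
So Theorem~\ref{thm-b} applies and gives (i).

(ii) By Lemma~\ref{lemma-depth}, $\depth L=\dim R_{\even}+\depth(L/R)$.
Substituting this in (i) gives the bound on $\dim R_{\odd}$.
Substituting it in $\depth L\le c$ gives the bound on $\dim R_{\even}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-2c}]
By Theorem~\ref{thm-a}(ii), $\dim R\le2c-2\depth(L/R)$.
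With Lemma~\ref{lemma-depth} this gives both inequalities.

Suppose that $\dim R=2c$.
Then $L=R$ and $\dim L_{\odd}=\dim L_{\even}=\depth L=c$.
So $X$ is elliptic, with homotopy Euler characteristic zero.
By Halperin's theorem~\cite{Hal77} its minimal model is pure; that is, it
has the stated form for some polynomials $f_i$.
Let $q_i$ be the quadratic part of $f_i$.

Apply Proposition~\ref{prop-poles} to $a_1,\dots,a_c$, with $\beta=0$.
The equation $\partial\xi_0+d\xi_1=0$ gives elements
$\eta_i\in\Lambda V[a_i^{-1}]$ of word length at least $-1$ with
$d\eta_i=1$.
Taking components of word length zero shows that $q_1,\dots,q_c$ generate
the unit ideal of $\Q[a_1,\dots,a_c][a_i^{-1}]$.
So $\Q[a_1,\dots,a_c]/(q_1,\dots,q_c)$ is finite dimensional, and the
$q_i$ form a regular sequence.

Conversely, suppose the $q_i$ form a regular sequence.
Let $\mathfrak m=(a_1,\dots,a_c)$.
Then $\mathfrak m^{c+1}\subset(q_1,\dots,q_c)$.
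By Nakayama's lemma $\mathfrak m^{c+1}\subset(f_1,\dots,f_c)$.
So the $f_i$ form a regular sequence, and the model is quasi-isomorphic to
$\Q[a_1,\dots,a_c]/(f_1,\dots,f_c)$.
Hence it has category at most $c$.
Its homotopy Lie algebra has dimension $2c$ and is its own radical.
So the category is exactly $c$ and equality holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-cones}]
A spherical $N$-cone has category at most $N$.
A simply-connected complex of dimension $n$ has category at most $n/2$.
Now apply Corollary~\ref{cor-2c}.
\end{proof}

\part{Applications}

\chapter{Topological Examples and Open Questions}\label{ch-examples}

We finish with examples that test the bounds, and with some questions that
remain.

\section{Topological examples}

\begin{eg}\label{eg-sharp}
\emph{Equality in Theorem~\ref{thm-a}.}

For $0\le j\le c$ let $X=(S^2)^{c-j}\times(S^3\vee S^3)^j$.
This complex has rational category $c$.
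Its radical comes from the $2$-spheres, so
$\dim R_{\odd}=\dim R_{\even}=c-j$.
The quotient $L/R$ is a product of $j$ free Lie algebras on two
generators, and has depth $j$.
So every inequality in Theorem~\ref{thm-a} is an equality.
The case $j=1$ shows that the bound $2c-2$ in Corollary~\ref{cor-2c} is
sharp.
\end{eg}

\begin{eg}\label{eg-odd}
\emph{A large radical with no even part.}

Let $r\ge2$.
The wedge of $r$ copies of $S^4$ has a minimal model
$\Q[b_1,\dots,b_r]\otimes\Lambda Z$, with $|b_i|=4$ and $Z=Z^{\ge7}$.
Substitute $b_i=a_i^2$, where $|a_i|=2$.
Since $\Q[a_1,\dots,a_r]$ is free over $\Q[b_1,\dots,b_r]$, the result is
the minimal model of a formal finite complex $X$ with
\[
H^*(X;\Q)=\Q[a_1,\dots,a_r]/(a_1^2,\dots,a_r^2)^2 .
\]
The rational category of $X$ equals its cup length, which is $r+2$.

A monomial of $dZ$ that contained some $b_i$ now has word length at least
three.
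So the $a_i$ do not occur in $d_1Z$.
Hence $L_X$ is the product of an abelian Lie algebra of dimension $r$ in
degree $1$ with the commutator subalgebra of a free Lie algebra on $r$
generators of degree $3$.
The second factor is free on at least two generators, so its radical is
zero.
Thus
\[
\dim R_{\even}=0\qquad\text{and}\qquad\dim R_{\odd}=r=\cat_0X-2 .
\]
\end{eg}

\begin{eg}
\emph{Subalgebras are not bounded.}

Let $X$ be the $4$-skeleton of $(\C P^\infty)^r$.
It is a spherical $2$-cone with $\pi_3(X)=0$.
So the image in $L_X$ of the homotopy of the $2$-skeleton is an odd
abelian subalgebra of dimension $r$.
By Theorem~\ref{thm-a}, its intersection with the radical has dimension at
most $2$.
So the theorem does not extend from ideals to subalgebras.
\end{eg}

\begin{eg}
\emph{Artinian algebras.}

Let $H$ be a finite dimensional, connected, evenly graded commutative
$\Q$-algebra whose augmentation ideal $\mathfrak m$ satisfies
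$\mathfrak m^{c+1}=0$.
The formal space with cohomology $H$ has rational category at most $c$.
Its homotopy Lie algebra is the Lie algebra $\pi^*(H)$ whose enveloping
algebra is $\Ext_H(\Q,\Q)$, regraded without change of parity.
So the radical of $\pi^*(H)$ has odd part and even part of dimension at
most $c$, whatever the number of generators and relations of $H$.
\end{eg}

\section{Open questions}

\begin{itemize}
\item
Theorem~\ref{thm-a} bounds the dimension of the radical, but not the
degrees in which it lives.
For a finite complex, can these degrees be bounded in terms of the
dimension of the complex?

\item
Can equality hold in Theorem~\ref{thm-a}(i) when
$\dim R_{\odd}>\dim R_{\even}$?
In Example~\ref{eg-odd} the two sides differ by one.

\item
For a finite complex $X$ and large primes $p$, the algebra
$H_*(\Omega X;\mathbb F_p)$ is the enveloping algebra of a Lie
algebra~\cite{Hal92}.
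Does the radical of this Lie algebra satisfy the same bounds?
Both Theorem~\ref{thm-lift} and Lemma~\ref{lemma-cm} use characteristic
zero.
\end{itemize}

\end{document}
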